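\documentclass[11pt]{amsart}

\usepackage{amsmath, amsfonts, amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bt}{\boldsymbol{\theta}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bi}{\mathbf{i}}

\begin{document}

\title{The cutoff window for riffle shuffles with biased cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  For riffle shuffles with any fixed bias and any number of piles, we
  locate the total variation cutoff to within a bounded number of
  shuffles. Only the leading term was known, and the answer can
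  contain a term in $\log\log n$ or $\log\log\log n$. For two piles we
  also find the limit profile for every bias, in total variation and
  in $\ell_r$ for all finite $r$. For moderate bias it comes from a
  stochastic heat equation with fractal noise. The proofs combine an
  expansion of the density with estimates for a self-similar measure.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

We study how many biased riffle shuffles it takes to mix $n$ cards.
Fix $d\ge2$ and a probability vector $\bt=(\theta_1,\dots,\theta_d)$
with positive entries. A $\bt$-shuffle cuts the deck into $d$ piles
with multinomial$(n,\bt)$ sizes and picks an interleaving of the piles
uniformly at random. Write $P^{*k}$ for the law of the deck after $k$
shuffles and $U$ for the uniform law. For $1\le r<\infty$ put
\[
  \ell_r(k)=\Big(\sum_w U(w)\Big|\frac{P^{*k}(w)}{U(w)}-1\Big|^r\Big)^{1/r},
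  \qquad\text{so that}\qquad \|P^{*k}-U\|_{TV}=\tfrac12\ell_1(k).
\]

For two piles, Assaf, Diaconis and Soundararajan \cite{ADS12} found
the cutoff, with its bounded window and its profile, in separation and
in $\ell_\infty$. They left a sharp analysis of total variation as an
open problem. Sellke \cite{Sel22} later located the total variation
cutoff with an error $o(\log n)$. We reduce this error to $O(1)$.

Let $p\ge p'$ be the two largest entries of $\bt$, and call pile $i$
\emph{heavy} if $\theta_i=p$. Piles $1$ and $d$ are the \emph{end}
piles. Put $q=\sum\theta_i^2$ and define $\tau$, $b$, $\kappa$ by
\begin{equation}
  \sum_i\theta_i^{4-\tau}=q^2,\qquad p^b=q^2,\qquad \kappa=\frac{7-\tau}{2}-b.
\end{equation}
We single out four cases.
\begin{itemize}
\item[(B)] $\kappa>0$.
\item[(C)] $\kappa=0$ and some end pile is heavy.
\item[(E)] $\kappa<0$, there is only one heavy pile, and it is an end pile.
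\item[(I)] $\kappa<0$, there is only one heavy pile, and it is not an end pile.
\end{itemize}
The letters stand for bulk, critical, edge and interior. Set
\begin{equation}
  k_n=\frac{\log(n/\Lambda_n)}{\log(1/p)},\qquad
  \Lambda_n=\begin{cases}
    n^{-\kappa/b}&\text{in case (B)},\\
    (\log n)^{-1/b}&\text{in case (C)},\\
    (\log\log n)^{\log_2(p/p')}&\text{in case (I)},\\
    1&\text{for all other }\bt.
  \end{cases}
\end{equation}

\begin{theorem}\label{thm:window}
  For every $\bt$ and every $1\le r<\infty$,
  \[
    \lim_{t\to\infty}\limsup_{n\to\infty}\ell_r(\lceil k_n+t\rceil)=0,
    \qquad
    \lim_{t\to\infty}\liminf_{n\to\infty}\|P^{*\lfloor k_n-t\rfloor}-U\|_{TV}=1.
  \]
\end{theorem}

The second theorem describes what happens inside the window. Call
$\bt$ \emph{arithmetic} if the numbers $\log\theta_i$ generate a
discrete group $\Delta\mathbb Z$.

\begin{theorem}\label{thm:profile}
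  Assume case (B), (C) or (E). Let $n\to\infty$ along a sequence on
  which $p^{k-k_n}\to\lambda\in(0,\infty)$. If $\bt$ is arithmetic and
  $\kappa\ge0$, assume also that $\frac12\log n$ converges modulo
  $\Delta$. Then, for $w$ uniform, $n!P^{*k}(w)$ converges in law and
  in all moments to a random variable $\cZ$. In particular
  \[
    \|P^{*k}-U\|_{TV}\to\tfrac12\E|\cZ-1|,\qquad
    \ell_r(k)\to\|\cZ-1\|_r\quad(1\le r<\infty).
  \]
  The limit is as follows.
  \begin{itemize}
  \item[(B)] $\cZ$ is the Wiener chaos series \eqref{e:chaos} with
    $\beta^2=\lambda^b$.
  \item[(C)] $\cZ=\exp(\sigma N-\sigma^2/2)$, where $N$ is standard
    normal and $\sigma^2$ is given by \eqref{e:sigma}.
  \item[(E)] Say $\theta_1=p$. Split an infinite sequence of
    independent uniform variables into consecutive groups numbered
    $j=0,1,2,\dots$, with independent Poisson sizes. Group $j$ has mean
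    size $\lambda\prod_e(\theta_{e+1}/p)$, where $e$ runs over the base
    $d$ digits of $j$. Sort each group. Then $\cZ$ is the density of
    the sorted sequence with respect to the original one.
  \end{itemize}
\end{theorem}

Every sequence with $k-k_n$ bounded has a subsequence of this kind.
For two piles $(\theta,1-\theta)$ with $\theta\ge1/2$, cases (B), (C)
and (E) are $\theta<\theta_*$, $\theta=\theta_*$ and $\theta>\theta_*$,
where $\theta_*\approx0.719$ (Remark~\ref{rem:two}). Thus
Theorem~\ref{thm:profile} covers every two-pile shuffle, and $k_n$
equals
\[
  \frac{(7-\tau)\log n}{4\log(1/q)},\qquad
  \frac{\log n+b^{-1}\log\log n}{\log(1/\theta)},\qquad
  \frac{\log n}{\log(1/\theta)}
\]
in the three cases. With three or more piles there are vectors $\bt$
outside (B), (C) and (E). For these we obtain the window but not the
profile.

Section~\ref{sec:shuffling} reviews earlier work and gives a formula
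for the density, which is expanded in Section~\ref{sec:blocks}.
Section~\ref{sec:selfsimilar} treats the self-similar measures that
govern the coefficients, and Section~\ref{sec:steps} bounds the
expansion. Both theorems are proved in Section~\ref{sec:main}.

\section{Riffle Shuffling}
\label{sec:shuffling}

For equal piles, Bayer and Diaconis \cite{BD92} found the cutoff at
$\frac32\log_d n$ and its Gaussian profile. Biased cuts were introduced
in \cite{DFP92} and studied in \cite{Ful98,Sta01}. Separation and
$\ell_\infty$ need $2\log n/\log(1/q)+O(1)$ shuffles \cite{ADS12}; see
\cite{FN26} for separation profiles with other cuts.

Lalley \cite{Lal00} identified the two obstructions to mixing in total
variation. They are a long increasing run, and an excess of ascents in
a fractal set of ``cold spots''. He conjectured the leading term of
$k_n$. Sellke \cite{Sel22} proved the conjecture, and Sellke, Shi and
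Wang \cite{SSW25} extended that first-order result to general cuts.
The exponent called $\theta_{\mathbf p}$ in \cite{Sel22} is our
$4-\tau$.

Several ideas below are borrowed. The random graph $G$ and the tests
behind the lower bounds go back to \cite{Lal00}. Bounding the distance
by the overlap of two copies of $G$, explored from both ends of the
deck, is the strategy of \cite{Sel22}. The passage from polynomial to
Wiener chaos follows the treatment of directed polymers in
\cite{AKQ14,CSZ17}, and the argument in case (C) is close to
\cite{CC21}. The use of the renewal theorem for correlations of
self-similar measures is as in \cite{LW93}.

\subsection*{Cells}

For a word $x$ of length $|x|\le k$ in the letters $1,\dots,d$, let
$\theta_x=\prod_i\theta_{x_i}$. Define intervals $J_x$ of length
$l_x=n\theta_x$ by taking $J_\varnothing=[0,n)$ and cutting $J_x$ into
$J_{x1},\dots,J_{xd}$ from left to right. We call $x$, or $J_x$, a
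\emph{node}, and a \emph{cell} if $|x|=k$. The longest cell inside
$J_x$ has length $\lambda_x=l_xp^{k-|x|}$. Put
\[
  \Lambda=\lambda_\varnothing=np^k,\qquad\text{so that}\qquad
  \Lambda/\Lambda_n=p^{k-k_n}.
\]
We always assume $\Lambda\le\sqrt n$. Let $g(t)$ be the length of the
cell containing $t$, with $g=0$ outside $[0,n)$.

Let $T_1<\dots<T_n$ be $n$ independent uniform points of $[0,n)$, in
order. Let $G$ be the set of $i$ such that $T_i$ and $T_{i+1}$ lie in
one cell. Regard a set $E\subseteq[n-1]$ as a set of edges $\{i,i+1\}$,
and call its connected components with at least two vertices
\emph{blocks}. Write $E!=\prod v!$, where $v$ runs over the numbers of
vertices in the blocks. With $V_1,\dots,V_n$ independent and uniform on
$[0,1]$, set
\[
  f_E=E!\,\one\{V_i<V_{i+1}\text{ for all }i\in E\},\qquad Z=\E_G f_G .
\]
Thus $Z$ is the density of the sequence obtained by sorting $V$ inside
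each block of $G$.

By \cite{DFP92} and \cite[Theorem 2.1]{Sta01}, $P^{*k}(w)$ is the sum
of $\theta_{x^{(1)}}\cdots\theta_{x^{(n)}}$ over the weakly increasing
sequences of cells that increase strictly at each descent of $w^{-1}$.
The cells containing $T_1,\dots,T_n$ form a given weakly increasing
sequence with probability
$(n!/G!)\,\theta_{x^{(1)}}\cdots\theta_{x^{(n)}}$. Hence
$Z=n!P^{*k}(w)$ when $V$ has the relative order of $w^{-1}$, and
\begin{equation}
  \ell_r(k)=\|Z-1\|_r.
\end{equation}
Reflecting $[0,n]$ reverses $\bt$. This changes neither $\ell_r(k)$ nor
the case to which $\bt$ belongs.

\section{Block Expansions}
\label{sec:blocks}

Put $\zeta_E=\sum_{F\subseteq E}(-1)^{|E\setminus F|}f_F$ and
$\eta(E)=\Pr(E\subseteq G)$. M\"obius inversion gives
$f_G=\sum_{E\subseteq G}\zeta_E$, so
\begin{equation}\label{e:expansion}
  Z=\sum_{E\subseteq[n-1]}\eta(E)\,\zeta_E .
\end{equation}
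The variable $\zeta_E$ is a product of independent factors, one for
each block. Since $\E f_F=1$ and $\|f_F\|_r=(F!)^{1-1/r}$, the factor
for a block with $v$ vertices has mean zero and $L^r$ norm at most
$2^{v}(v!)^{1-1/r}$. For a single edge it is
$\xi_i=\operatorname{sgn}(V_{i+1}-V_i)$.

Fix $r\ge2$ and $A\ge16r$, and define
\[
  \omega_v=A^v(v!)^{2-2/r},\qquad \omega(E)=\prod_{\text{blocks}}\omega_v .
\]
From now on $C$ and $c$ are positive constants that depend only on
$\bt,r,A$ and on any bound explicitly assumed for $\Lambda$ or
$\Lambda/\Lambda_n$.

\begin{lemma}\label{lem:moment}
  For real coefficients $a_E$,
  $\ \|\sum_Ea_E\zeta_E\|_r^2\le\sum_E\omega(E)a_E^2$.
\end{lemma}

\begin{proof}
  We use the inequality $\|X+Y\|_r^2\le\|X\|_r^2+(r-1)\|Y\|_r^2$, valid
  when $\E(Y\mid X)=0$ and $r\ge2$ \cite[Proposition 2.1]{Rio09}.
  Grouping by the last block, write the sum as
  $a_\varnothing+\sum_{v,i}F_{i,v}\zeta_{i,v}$. Here $\zeta_{i,v}$ is
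  the factor for the block $\{i,\dots,i+v-1\}$, and $F_{i,v}$ is a sum
  of the same kind in $V_1,\dots,V_{i-1}$. For fixed $v$ and fixed $i$
  modulo $v$, the terms are martingale differences. Combine these
  classes by the triangle inequality and Cauchy--Schwarz with weights
  $1/(v2^v)$. This bounds the squared norm by
  \[
    a_\varnothing^2+(r-1)^2\sum_{v,i}v2^v\|\zeta_{i,v}\|_r^2\|F_{i,v}\|_r^2
    \le a_\varnothing^2+\sum_{v,i}\omega_v\|F_{i,v}\|_r^2 .
  \]
  Induction on $n$ finishes the proof.
\end{proof}

Next we pass to a Poisson process of rate one, started at a point $t$
and moving to the right. Let $\eta_t(E)$ be the probability that its
$i$th and $(i+1)$st arrivals lie in one cell for every $i\in E$. Write
$\eta^+=\eta_0$, and $\eta^-$ for the same quantity with $\bt$
reversed. Let $\gamma_j$ be the Gamma$(j)$ density.

Put $T_0=0$ and $T_{n+1}=n$. The indices in $\{0,\dots,n\}\setminus E$
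form runs, which we call the \emph{gaps} of $E$. Choose a longest gap.
Let $E'$ be the part of $E$ to its left, and let $E''$ be the image
under $i\mapsto n-i$ of the part to its right. The map
$E\mapsto(E',E'')$ is injective.

\begin{lemma}\label{lem:split}
  $\eta(E)^2\le C(|E|+1)\,\eta^+(E')^2\eta^-(E'')^2$.
\end{lemma}

\begin{proof}
  The points $T_i$ are Poisson arrivals conditioned on $T_{n+1}=n$. Say
  the chosen gap runs from $T_i$ to $T_{i+j}$. Compare
  $(T_1,\dots,T_i)$ and $(T_n,\dots,T_{i+j})$ with independent Poisson
  processes leaving $0$ and $n$. The relative density is
  $\gamma_j(T_{i+j}-T_i)/\gamma_{n+1}(n)\le C\sqrt{n/j}$. Finally
  $j\ge\max\{1,(n+1-|E|)/(|E|+1)\}$, so $n/j\le2(|E|+1)$.
\end{proof}

The factor $|E|+1$ is absorbed by doubling $A$. So our task is to bound
\[
  \|\eta^\pm\|^2=\sum_{E\subseteq[n-1]}\omega(E)\eta^\pm(E)^2 .
\]

\section{Self-similar Measures}
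\label{sec:selfsimilar}

From $\sum\theta_i^4<q^2\le\sum\theta_i^3$ and $p^{4-\tau}<q^2\le p^2$
we get
\[
  0<\tau\le1,\qquad 2\le b<4-\tau,\qquad \kappa\ge3-b .
\]
For equal piles, $\tau=\kappa=1$ and $b=2$. Define
\begin{equation}\label{e:mass}
  M_x=\int_{J_x}g=l_x^2q^{k-|x|},\qquad
  e_x=M_x^2\,l_x^{-\tau}=\lambda_x^b\,l_x^{4-\tau-b}.
\end{equation}
Then $e_{xi}=\nu_ie_x$, where $\nu_i=\theta_i^{4-\tau}/q^2$ and
$\sum\nu_i=1$.

The \emph{$\delta$-nodes} of $J_x$ are the shortest extensions $y$ of
$x$ with $l_y\le\delta$ or $|y|=k$. They partition $J_x$. If
$l_x\le\delta$ there is only one, and otherwise each has length at
least $c\delta$. For $f\ge0$ define the \emph{energy}
\[
  \cE_\delta(f)=\int_\R\Big(\frac1\delta\int_s^{s+\delta}f\Big)^2ds
  \ \le\ \min\big(\|f\|_2^2,\ \|f\|_1^2/\delta\big).
\]
If the functions $f_i$ live on disjoint intervals of length at least
$c\delta$, then their moving averages have bounded overlap. So in that
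case $\cE_\delta(\sum f_i)\le C\sum\cE_\delta(f_i)$.

\begin{lemma}\label{lem:energy}
  For every node $x$, every $\delta>0$ and every interval $I$ of length
  $L\ge1$,
  \[
    \cE_\delta(g\one_{J_x})\le C\delta^{\tau-1}e_x,\qquad
    \cE_{\sqrt L}(g\one_{I\cap J_x})\le C\lambda_x^bL^\kappa .
  \]
\end{lemma}

\begin{proof}
  A node with $l_y\le\delta$ has energy at most
  $M_y^2/\delta\le\delta^{\tau-1}e_y$. A cell with $l_y>\delta$ has
  energy at most $l_y^3=l_y^{\tau-1}e_y\le\delta^{\tau-1}e_y$. Summing
  over the $\delta$-nodes of $J_x$ gives the first bound.

  The interval $I$ meets boundedly many $L$-nodes $y$ of $J_x$. If
  $l_y\le L$, the first bound and \eqref{e:mass} give
  $C\lambda_y^bL^\kappa$. Otherwise $y$ is a cell longer than $L$, and
  it contributes at most
  $L\lambda_y^2\le\lambda_y^bL^{3-b}\le\lambda_y^bL^\kappa$.
\end{proof}

\subsection*{The limiting noise}

Rescale the nodes to $[0,1]$ and allow words of any length. Let $\mu$
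and $\nu$ be the laws of a point of $[0,1]$ whose letters are
independent, with probabilities $\theta_i^2/q$ and $\nu_i$
respectively. Neither measure has atoms. Write
$\nu_x=\prod_i\nu_{x_i}$.

\begin{lemma}\label{lem:renewal}
  Let $n\to\infty$ through real values, with $\frac12\log n$ converging
  modulo $\Delta$ if $\bt$ is arithmetic. The image of
  $n^{\tau/2}\mu\otimes\mu$ under $(s,s')\mapsto(s,\sqrt n(s'-s))$
  converges vaguely to $\nu\otimes\cK$, where $\cK$ is a symmetric
  measure on $\R$ with $cz^\tau\le\cK[-z,z]\le Cz^\tau$. If $\bt$ is
  not arithmetic, then
  \[
    \cK(dz)=K_0|z|^{\tau-1}dz,\qquad
    K_0=\frac{\iint(s'-s)^{-\tau}\mu(ds)\mu(ds')}{\sum\nu_i\log(1/\theta_i)},
  \]
  where the integral is over pairs $s<s'$ with different first letters.
\end{lemma}

\begin{proof}
  Let $X(h)$ be the measure of the set of such pairs with $s'-s\le h$.
  A node $x$ has $\mu$-mass
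  $\nu_x^{1/2}\theta_x^{\tau/2}\le\theta_x^{\tau/2+c}$. So an interval
  of length $h$ has mass at most $Ch^{\tau/2+c}$. The pairs counted by
  $X(h)$ lie within $h$ of one of $d-1$ points, and therefore
  $X(h)\le\min(1,Ch^{\tau+2c})$. Sorting all pairs by their longest
  common prefix gives
  \[
    R(h):=h^{-\tau}\mu\otimes\mu\{0<s'-s\le h\}
    =\sum_x\nu_x\,(h/\theta_x)^{-\tau}X(h/\theta_x).
  \]
  This is a renewal sum for the walk with steps $\log(1/\theta_i)$
  taken with probabilities $\nu_i$. The function
  $u\mapsto e^{\tau u}X(e^{-u})$ is directly Riemann integrable. By the
  key renewal theorem \cite[Chapter XI]{Fel71}, $R$ is bounded, and
  $R(h)\to K_0/\tau$ as $h\to0$ if $\bt$ is not arithmetic. In the
  arithmetic case $R(he^{-j\Delta})$ converges as $j\to\infty$, for
  each $h$. Since $h^\tau R(h)$ is monotone, the second marginal
  converges to a measure $\cK$ in both cases. Pairs lying in a common
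  maximal node of length at most $h\le1$ have total measure
  $\sum\nu_y\theta_y^\tau\ge ch^\tau$, which gives the lower bound on
  $\cK$.

  Pairs lying in a fixed node $y$ contribute $\nu_yR(h/\theta_y)$ to
  $R(h)$, so their limit is $\nu_y\cK$. These limits add up to $\cK$
  over the words of any given length. Hence the joint limit is
  $\nu\otimes\cK$.
\end{proof}

For functions on $[0,1]\times\R$ define
\begin{gather*}
  \langle f,f'\rangle=\frac1{12}\iiint f(s,y)f'(s,y+z)\,dy\,\cK(dz)\,\nu(ds),\\
  a_i(f)=\frac12\int f(i/n,y)\,g(i+\sqrt n\,y)\,dy\qquad(1\le i<n).
\end{gather*}
If $|f(s,y)|\le e^{-c|y|}$, then Lemma~\ref{lem:energy} gives
\begin{equation}\label{e:domination}
  \sum_ia_i(f)^2\le C\cE_{\sqrt n}(g)\le C\Lambda^bn^\kappa .
\end{equation}

\begin{lemma}\label{lem:covariance}
  Let $n\to\infty$ as in Lemma~\ref{lem:renewal}, with $\Lambda\to0$.
  If $f,f'$ are continuous with compact support in $(0,1)\times\R$,
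  then
  $\sum_ia_i(f)a_i(f')=(3\langle f,f'\rangle+o(1))\Lambda^bn^\kappa$.
\end{lemma}

\begin{proof}
  Put $F(s,z)=\int f(s,y)f'(s,y+z)\,dy$. The sum over $i$ is a Riemann
  sum, and it equals
  \[
    \frac1{4\sqrt n}\iint_{|t-t'|\le C\sqrt n}
    \Big(F\Big(\frac tn,\frac{t'-t}{\sqrt n}\Big)+o(1)\Big)g(t)g(t')\,dt\,dt'.
  \]
  The measure $g(t)\,dt$ gives each cell the same mass as $n^2q^k\mu$,
  rescaled to $[0,n]$. As the cells are short, we may replace one by
  the other. Now apply Lemma~\ref{lem:renewal} and
  $n^{7/2}q^{2k}=n^{\tau/2}\Lambda^bn^\kappa$.
\end{proof}

In particular $\langle\cdot,\cdot\rangle$ is positive semidefinite. Let
$W$ be the centered Gaussian field with this covariance. Let
$\psi_m(\mathbf s,\mathbf y)$ be the joint density of a standard
Brownian bridge at times $0<s_1<\dots<s_m<1$, and let it be zero for
unordered times. Define, by multiple Wiener--It\^o integrals,
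\begin{equation}\label{e:chaos}
  \cZ=1+\sum_{m\ge1}\beta^m\int\psi_m(\mathbf s,\mathbf y)\,
  W(ds_1,dy_1)\cdots W(ds_m,dy_m).
\end{equation}
Convergence in $L^2$ for $\kappa>0$ is part of the proof of
Theorem~\ref{thm:profile}. The series is the chaos expansion for the
stochastic heat equation
$\partial_su=\frac12\partial_y^2u+\beta u\dot W$, started from a point
mass at $0$, evaluated at $(1,0)$ and normalized to have mean one.

\begin{remark}
  For equal piles, $\nu$ and $\cK$ are Lebesgue measures. Then $\cZ$ is
  lognormal with $\sigma^2=\beta^2/12$, and we recover the profile of
  \cite{BD92}. In the non-arithmetic case, with independent bridges
  $B$ and $B'$,
  \[
    \E\cZ^2=\E\exp\Big(\frac{\beta^2K_0}{12}\int_0^1|B_s-B'_s|^{\tau-1}\nu(ds)\Big).
  \]
  The exponent is now random, because the positions of different cold
  spots fluctuate together.
\end{remark}

\section{Sums over Blocks}
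\label{sec:steps}

Describe a set $E$ with $m$ blocks by its \emph{steps}
$(j_1,v_1),\dots,(j_m,v_m)$. Block $a$ has $v_a$ vertices and starts
$j_a$ places after the end of the previous block, or after $0$ if
$a=1$. Only $1\le j_a\le n$ is needed. The \emph{scale} of a step is
the power of two $L$ with $L\le j<2L$. For Poisson arrivals
$T_1,T_2,\dots$ after $t$, put
\[
  K_{j,v}F(t)=\E\big[F(T_{j+v-1});\ T_j,\dots,T_{j+v-1}\text{ lie in one cell}\big].
\]
The Markov property gives
$\eta_t(E)=K_{j_1,v_1}\cdots K_{j_m,v_m}1(t)$.

The \emph{weight from $t$} of a family of sets is
$\sum\omega(E)\eta_t(E)^2$. Suppose that each sequence of steps in a
family $\mathcal A$ is followed by each one in a family $\mathcal B$.
Let $F(s)^2$ be the weight of $\mathcal B$ from $s$. By Minkowski's
inequality, the weight from $t$ of the combined family is at most
\begin{equation}\label{e:minkowski}
  \sum_{E\in\mathcal A}\omega(E)\big(K_{j_1,v_1}\cdots K_{j_m,v_m}F(t)\big)^2 .
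\end{equation}
In particular, suprema of weights over the starting point are
submultiplicative. The same holds if blocks are required to lie in
given unions of cells.

Let $S_t(L_1,\dots,L_m)$ be the weight from $t$ of the sets whose steps
have the given scales. Let $S_t(L;Y)$ be the weight of single steps of
scale $L$ whose block is required to lie in $Y$.

\begin{lemma}\label{lem:steps}
  The following bounds hold.
  \begin{itemize}
  \item[(i)] $S_t(L;J_x)\le Ce^{C\lambda_x^r}\lambda_x^bL^\kappa$. The
    terms with $v\ge3$ satisfy this with an extra factor $\lambda_x^2$.
    If $t$ is at distance $D\ge4L$ from $J_x$, there is an extra factor
    $e^{-c\sqrt D}$.
  \item[(ii)] If $\theta_1<p$, then
    $S_0(L)\le Ce^{C\Lambda^r}\Lambda^bL^\kappa(L/n)^c$.
  \item[(iii)] If $\kappa=0$ and $\Lambda$ is bounded, then
    $S_t(L,L')\le C\Lambda^{2b}\min(1,L'/L)^c$.
  \end{itemize}
\end{lemma}

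\begin{proof}
  Stirling's formula gives $\gamma_j\le Ch_j$, where
  $h_j(u)=j^{-1/2}e^{-c|u-j|/\sqrt j}$. Put $I_z=t+[zL,(z+1)L)$. For
  $s\in I_z$ and $L\le j<2L$ we have
  $h_j(s-t)\le Ce^{-c|z|}L^{-1/2}e^{-c|s-t-j|/\sqrt L}$. The last kernel
  is dominated by a summable combination of moving averages of width
  $\sqrt L$. So, for $f\ge0$,
  \begin{equation}\label{e:onestep}
    \sum_{L\le j<2L}\Big(\int h_j(s-t)f(s)\,ds\Big)^2
    \le C\sum_{z\in\mathbb Z}e^{-c|z|}\cE_{\sqrt L}(f\one_{I_z}).
  \end{equation}

  (i) The chance of $v-1$ further arrivals in the cell of $s$ is at most
  $g(s)^{v-1}/(v-1)!$. Hence
  \[
    K_{j,v}\one_{J_x}(t)\le\frac{\lambda_x^{v-2}}{(v-1)!}\int_{J_x}\gamma_j(s-t)g(s)\,ds,
    \qquad
    \sum_{v\ge2}\frac{\omega_v\lambda_x^{2v-4}}{(v-1)!^2}\le Ce^{C\lambda_x^r}.
  \]
  Apply \eqref{e:onestep} and Lemma~\ref{lem:energy}. When $D\ge4L$ we
  have $|s-t-j|/\sqrt j\ge\sqrt{D/2}$ on $J_x$, and halving the constant
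  in $h_j$ gives the extra factor.

  (ii) Let $x=1\cdots1$ be the longest such word with
  $J_x\supseteq[0,(|z|+1)L)\cap[0,n)$. Either $|x|=k\ge c\log n$ or
  $l_x\le C(|z|+1)L$. In both cases
  $\lambda_x=\Lambda(\theta_1/p)^{|x|}\le C\Lambda((|z|+1)L/n)^c$. Use
  this for the term $z$ of \eqref{e:onestep}.

  (iii) By (i) we may assume $L'\le L$. Put $H=\max(L',\sqrt L)$ and cut
  $\R$ into consecutive intervals $I'_i$ of length $H$. Let $\rho_i$ be
  the largest value of $\lambda_y^b$ over the $H$-nodes of $[0,n)$ that
  meet $I'_i$, or $0$ if there are none. These nodes have length
  comparable to $H$. Since $\kappa=0$ means $4-\tau-b=(1-\tau)/2$,
  Lemma~\ref{lem:energy} gives
  \[
    \cE_{\sqrt L}(g\one_{I'_i})\le C(H/L)^{(1-\tau)/2}\rho_i .
  \]
  By \eqref{e:onestep} and the same lemma,
  $S_s(L')\le C\sum_{i'}e^{-c|i-i'|}\rho_{i'}$ for $s$ in any cell that
  meets $I'_i$. Insert this in \eqref{e:minkowski} and apply
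  \eqref{e:onestep} once more. Splitting the energy over the intervals
  $I'_i$ and using Cauchy--Schwarz, we obtain
  \[
    S_t(L,L')\le C(H/L)^{(1-\tau)/2}\sup_{|I|=L}\ \sum_{I'_i\cap I\ne\varnothing}\rho_i^2
    \le C\sup_x\sum_y\lambda_y^{2b}(l_y/l_x)^{(1-\tau)/2}.
  \]
  Here $x$ runs over the $L$-nodes of $[0,n)$, and $y$ over the
  $H$-nodes of $J_x$. Now
  $\sum_i(\theta_i/p)^b\theta_i^{(1-\tau)/2}=\sum\nu_i=1$, and the piles
  are not all equal. So
  $\sum_i(\theta_i/p)^{2b}\theta_i^{(1-\tau)/2-c}\le1$ for some $c>0$.
  Iterating this down the tree bounds the sum over $y$ by
  $C\Lambda^{2b}(H/L)^c$. Finally $H/L\le(L'/L)^{1/2}$.
\end{proof}

\subsection*{A recursion along the heavy letter}

When $\kappa<0$, single steps near long cells have large weight, and we
need more than Lemma~\ref{lem:steps}. For a union of cells $Y$, let
$N_m(t,Y)^2$ be the weight from $t$ of the sets with $m$ blocks, all
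required to lie in $Y$. Put
\[
  \Xi(\alpha)=\sum_{m\ge0}\ \sup_{x:\,\lambda_x\le\alpha}\ \sup_tN_m(t,J_x),
  \qquad N_0=1 .
\]

\begin{proposition}\label{prop:recursion}
  If $\kappa<0$ and there is only one heavy pile, then
  \[
    \log\Xi(\Lambda)\le\exp\big(C(1+\Lambda)^{1/\log_2(p/p')}\big).
  \]
\end{proposition}

\begin{proof}
  Write $u=p'/p<1$, and write $*$ for the heavy letter. Summing
  Lemma~\ref{lem:steps}(i) over scales and using $b\ge2$ gives
  \begin{equation}\label{e:far}
    N_1(t,J_y)\le C\lambda_ye^{C\lambda_y^r}(1+\operatorname{dist}(t,J_y))^{-c}.
  \end{equation}
  By submultiplicativity, $\Xi(\delta)\le2$ for a small constant
  $\delta$. We shall bound $\Xi(\alpha)$ in terms of $\Xi(u\alpha)$.

  First let $Y$ be a cell of length at most $\alpha$, and let $t\in Y$.
  A set $E$ whose last vertex is $M$ needs $M$ arrivals in $Y$, which
  has probability at most $\alpha^M/M!$. There are at most $2^M$ such
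  sets, and each has $\omega(E)\le A^M(M!)^{2-2/r}$. So they contribute
  at most $(C\alpha)^M(M!)^{-1/r}$ to $\sum_mN_m$. For $t\notin Y$, use
  \eqref{e:far} for the first step. Thus the sum of $\sup N_m$ over $m$
  is at most $Ce^{C\alpha^r}$ for such cells.

  Now let $\lambda_x\le\alpha$. Partition $J_x$ into \emph{pieces},
  namely the cell $x{*}\cdots{*}$ and the nodes $x{*}\cdots{*}\,i$ with
  $i\ne*$. The latter have $c\lambda_x\le\lambda_y\le u\alpha$. The
  \emph{height} of a piece $y$ is $h=k-|y|$, and there are at most $d$
  pieces of each height. In each piece mark the left endpoint $t_y$ of
  the cell $y\,1\,d\,1\,d\cdots$. The marks cut $J_x$ into segments, and
  each segment lies in at most two adjacent pieces. Let $\Theta_m$ be
  the supremum of $N_m(t,Y)$ over all $t$, all such $x$ and all segments
  $Y$, and put $\Theta(z)=\sum\Theta_mz^m$. A path visits two adjacent
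  pieces in order, so
  \[
    \Theta(1)\le\big(\Xi(u\alpha)+Ce^{C\alpha^r}\big)^2 .
  \]

  We claim that the segment $Y$ starting at $t_y$ satisfies
  \begin{equation}\label{e:entry}
    N_1(t,Y)\le Ce^{C\alpha^r}p^{ch}\qquad\text{for all }t\le t_y .
  \end{equation}
  For $h\le2$ this is \eqref{e:far}, so let $h\ge3$. The next piece is
  at distance at least $cl_y\ge c\lambda_xp^{-h}$ from $t_y$, and
  \eqref{e:far} handles it. Let $y_j$ be $y$ followed by the first $j$
  letters of $1\,d\,1\,d\cdots$. At least one of the letters $1$ and $d$
  is not heavy, so $\lambda_{y_j}\le\alpha u^{(j-1)/2}$. The node $J_y$
  consists of the cell $y_h$ and, for $0\le j<h$, the children of $y_j$
  other than $y_{j+1}$. For $j\le h-3$, the alternation of letters keeps
  $t_y$ at distance at least $cl_{y_j}=c\lambda_{y_j}p^{j-h}$ from these
  children. Use \eqref{e:far}, where we may take $c\le1/2$. For every
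  $j\le h$, the nodes of level $j$ to the right of $t_y$ then contribute
  at most
  \[
    Ce^{C\alpha^r}\lambda_{y_j}^{1/2}p^{c(h-j)}\le Ce^{C\alpha^r}u^{j/4}p^{c(h-j)} .
  \]
  Summing over $j$ proves \eqref{e:entry}, with a smaller $c$.

  A path from $t$ first places some blocks, possibly none, in the first
  segment that is not entirely to the left of $t$. Every later segment
  that it uses is entered by a step to which \eqref{e:entry} applies.
  Hence $N_m(t,J_x)$ is at most the coefficient of $z^m$ in
  \[
    \Theta(z)\prod_{h\ge0}\big(1+Ce^{C\alpha^r}p^{ch}z\,\Theta(z)\big)^d,
  \]
  which does not depend on $x$ or $t$. For $B\ge1$ we have
  $\sum_h\log(1+Bp^{ch})\le C(1+\log B)^2$. Setting $z=1$ gives
  \[
    \log\Xi(\alpha)\le C\big(1+\alpha^r+\log\Xi(u\alpha)\big)^2 .
  \]
  So $Q(\alpha)=C'(1+\alpha^r+\log\Xi(\alpha))$ satisfies
  $Q(\alpha)\le Q(u\alpha)^2$ for a large constant $C'$. Iterate $R$
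  times, where $R\ge0$ is least with $u^R\Lambda\le\delta$. This gives
  $Q(\Lambda)\le\exp(C2^R)$, and
  $2^R\le C(1+\Lambda)^{1/\log_2(1/u)}$.
\end{proof}

\begin{proposition}\label{prop:sum}
  Fix $r$ and $A$.
  \begin{itemize}
  \item[(a)] For every $\bt$ and $\varepsilon>0$ there is $\lambda_0>0$
    with the following property. If $\Lambda/\Lambda_n\le\lambda_0$ and
    $n$ is large, then $\|\eta^\pm\|^2\le1+\varepsilon$.
  \item[(b)] In cases (B), (C) and (E), $\|\eta^\pm\|$ is bounded when
    $\Lambda/\Lambda_n$ is bounded.
  \end{itemize}
\end{proposition}

\begin{proof}
  By reflection it is enough to treat $\eta^+$. Put
  $\lambda=\Lambda/\Lambda_n$.

  (a) Leave aside case (I), and the case where $\kappa=0$ and no end
  pile is heavy. For all other $\bt$, Lemma~\ref{lem:steps}(i) gives
  $\sum_{L\le n}S_t(L)\le C\lambda^b$ when $\lambda\le1$. So
  $\|\eta^+\|^2\le\sum_m(C\lambda^b)^m$.

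  Suppose that $\kappa=0$ and no end pile is heavy, and put $L_0=n$.
  Apply Lemma~\ref{lem:steps}(iii) to the pairs of steps
  $(1,2),(3,4),\dots$. Alternatively, apply (ii) to step $1$ and (iii)
  to the pairs $(2,3),(4,5),\dots$. The geometric mean of the two bounds
  is
  \[
    S_0(L_1,\dots,L_m)\le(C\lambda^b)^m\prod_{a=1}^m\min(1,L_a/L_{a-1})^{c}.
  \]
  We have $\min(1,x)^2=x\min(x,1/x)$, and the ratios multiply to
  $L_m/n\le1$. So the sum over all scales is again at most
  $(C\lambda^b)^m$.

  In case (I), Proposition~\ref{prop:recursion} gives
  $\log\Xi(\Lambda)\le\sqrt{\log n}$ when $\lambda$ is small and $n$ is
  large. Lemma~\ref{lem:steps}(ii) bounds the weight of the first step
  by $Ce^{C\Lambda^r}n^{-c}$. Hence
  $\|\eta^+\|^2-1\le Ce^{C\Lambda^r}n^{-c}\,\Xi(\Lambda)^2\to0$.

  (b) In case (E), $\|\eta^+\|\le\Xi(\Lambda)\le C$. In case (B) the
  scales of a set $E\subseteq[n-1]$ add up to at most $n$. So for any
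  $M\ge1$ the sets with $m$ blocks have weight at most
  \[
    e^M\Big(\sum_LC(L/n)^\kappa e^{-ML/n}\Big)^m\le e^M(CM^{-\kappa})^m ,
  \]
  and we take $M$ large.

  In case (C), each of the $O(\log n)$ scales has weight $O(1/\log n)$.
  Sequences of $m$ steps with strictly increasing scales therefore have
  weight at most $C^m/m!$. By Lemma~\ref{lem:steps}(iii), all other
  sequences have weight $O_m(1/\log n)$. Both bounds are uniform in $t$.
  So for some fixed $m$ and all large $n$, the weight of $m$ steps is at
  most $1/2$. Submultiplicativity finishes the proof.
\end{proof}

\section{Main Results}
\label{sec:main}

\subsection*{The upper bound}

We may assume $r\ge2$. By \eqref{e:expansion} and
Lemmas~\ref{lem:moment} and~\ref{lem:split},
\[
  \ell_r(k)^2\le\sum_{E\ne\varnothing}\omega(E)\eta(E)^2
  \le C\big(\|\eta^+\|^2\|\eta^-\|^2-1\big),
\]
where $A$ is doubled on the right. Proposition~\ref{prop:sum}(a) now
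gives the first assertion of Theorem~\ref{thm:window}.

\subsection*{The profiles}

We prove Theorem~\ref{thm:profile}. By Proposition~\ref{prop:sum}(b),
$\|Z\|_r$ is bounded for every $r$, so it is enough to prove
convergence in law. Since $A$ is arbitrary, the terms of
\eqref{e:expansion} with $|E|>M$ have squared norm $O(2^{-M})$. So we
may bound $|E|$. By Lemmas~\ref{lem:moment} and~\ref{lem:split}, we may
also discard any family of sets whose steps in $E'$ or $E''$ have small
weight.

\smallskip
\emph{Case (E).} Say $\theta_1=p$, so that $\theta_d<p$. By
Lemma~\ref{lem:steps}(ii), the sets with $E''\ne\varnothing$ have weight
$o(1)$. By part (i) of that lemma, the sets having a step with $j\ge J$
have weight $O_M(J^\kappa)$. Only finitely many sets remain.

The initial cells converge to the tiling of $[0,\infty)$ by intervals
whose lengths are the Poisson means in the theorem. The points
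$T_1,T_2,\dots$ converge in law to a Poisson process. So $\eta(E)$ has a
limit $\eta_\infty(E)$ for each fixed $E$, and
$Z\to\cZ=\sum\eta_\infty(E)\zeta_E$ in $L^2$. For a bounded function $F$
of finitely many coordinates, $\E[ZF(V)]$ is the mean of $F$ after
sorting along $G$. Passing to the limit identifies $\cZ$ as the stated
density.

\smallskip
\emph{Preparation for cases (B) and (C).} Here $\Lambda\to0$, so by
Lemma~\ref{lem:steps}(i) we may discard blocks with $v\ge3$. What is
left is $1+\sum_m\sum_{\bi}\eta(\bi)\xi_{i_1}\cdots\xi_{i_m}$, where
$\bi=\{i_1<\dots<i_m\}$ has no two consecutive elements. If
$j_1,\dots,j_{m+1}$ are the lengths of the gaps of $\bi$, then
\begin{equation}\label{e:exact}
  \eta(\bi)=\frac1{\gamma_{n+1}(n)}\int\prod_{a=1}^{m+1}\gamma_{j_a}(t_a-t'_{a-1})
  \prod_{a=1}^me^{-(t'_a-t_a)}\,dt_a\,dt'_a .
\end{equation}
Here $t'_0=0$, $t_{m+1}=n$, and each pair $t_a<t'_a$ lies in one cell.
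The pairs in a cell $J$ have measure $\frac12\int_Jg$.

Let $\varphi_s$ be the centered normal density of variance $s$. The
local limit theorem, together with the exponential tail bound for
$\gamma_j$, gives
\begin{equation}\label{e:llt}
  \gamma_j(u+O(1))=\varphi_j(u-j)+o(1)h_j(u)\qquad(j\to\infty)
\end{equation}
uniformly in $u$, after reducing the constant in $h_j$.

The variables $\xi_i$ are bounded and $1$-dependent, with
$\E\xi_i\xi_{i+1}=-1/3$. Suppose that $\sum a_i^2$ converges,
$\max|a_i|\to0$ and $\sum(a_{i+1}-a_i)^2\to0$. By the central limit
theorem for $1$-dependent arrays,
\begin{equation}\label{e:clt}
  \sum a_i\xi_i\ \text{ is asymptotically normal with variance }\ \tfrac13\lim\sum a_i^2 .
\end{equation}

\smallskip
\emph{Case (B).} Now $\Lambda^bn^\kappa\to\beta^2$. Put
$W_n(f)=\sum a_i(f)\xi_i$ for $f$ continuous with compact support in
$(0,1)\times\R$. We have $|a_i(f)|=O(\Lambda)$. Uniform continuity and
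\eqref{e:domination} give $\sum(a_{i+1}(f)-a_i(f))^2\to0$. By
Lemma~\ref{lem:covariance} and \eqref{e:clt}, the variables $W_n(f)$
converge jointly in law to $\beta W(f)$.

Fix $m$ and a small $\varepsilon$. Let $\chi(\mathbf s)\in[0,1]$ be
continuous, equal to $0$ if some spacing of $0,s_1,\dots,s_m,1$ is below
$\varepsilon$, and equal to $1$ if all are above $2\varepsilon$. A gap
shorter than $3\varepsilon n$ is not the longest one, so it is a step of
$E'$ or $E''$. By Lemma~\ref{lem:steps}(i), replacing $\eta(\bi)$ by
$\chi(\bi/n)\eta(\bi)$ costs $O_m(\varepsilon^\kappa)$ in squared norm.
On the support of $\chi$, formulas \eqref{e:exact} and \eqref{e:llt}
give
\[
  \eta(\bi)=\int\Big(\psi_m(\bi/n,\mathbf y)+o(1)\prod_ae^{-c|y_a|}\Big)
  \prod_a\tfrac12g(i_a+\sqrt n\,y_a)\,dy_a .
\]
The error is negligible by \eqref{e:domination}.

Using a partition of unity, approximate $\chi\psi_m$ to within
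$\delta\prod e^{-|y_a|}$ by a finite sum of products
$f_1\otimes\dots\otimes f_m$. We take the $f_a$ continuous and compactly
supported, with disjoint and ordered supports in time. This changes both
the discrete sum and the Wiener--It\^o integral by $O_m(\delta)$ in
$L^2$. For large $n$, one such product contributes exactly
$\prod W_n(f_a)$ to the discrete sum. This converges to
$\beta^m\prod W(f_a)$, which is the corresponding term of
\eqref{e:chaos}.

The same approximation and Lemma~\ref{lem:covariance} show that
$\sum_\bi\chi(\bi/n)^2\eta(\bi)^2$ tends to
$(3\beta^2)^m\|\chi\psi_m\|^2$, in the tensor power of
$\langle\cdot,\cdot\rangle$. This holds for every continuous cutoff
supported on positive spacings. By monotone convergence, our bounds for
short gaps and for large $m$ therefore pass to \eqref{e:chaos}. So that
series converges in $L^2$. Letting $n\to\infty$, then $\delta\to0$,
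$\varepsilon\to0$ and $M\to\infty$, proves case (B).

\smallskip
\emph{Case (C).} Now $\Lambda^b\log n\to\lambda^b$. Put $D=\log n$. Call
$\bi$ \emph{separated} if, in each of $E'$ and $E''$, all steps satisfy
$D\le j_a\le n/D$ and $j_{a+1}\ge Dj_a$. By Lemma~\ref{lem:steps}(i) and
(iii), the other sets with $m$ blocks have weight $O_m(\log D/\log n)$.
Define
\[
  a_i=\tfrac12\int\varphi_i(t-i)g(t)\,dt\qquad(i\le n/2),
\]
and define $a_i$ by reflection for $i>n/2$. Let $\tilde a_i$ be the same
integral with $h_i(t)$ in place of $\varphi_i(t-i)$. By
\eqref{e:onestep}, each dyadic range of $\min(i,n-i)$ contributes
$O(1/\log n)$ to $\sum a_i^2$ and to $\sum\tilde a_i^2$.

Take $\bi$ separated. In \eqref{e:exact} use the variables
$z_a=(t_a-i_a)/\sqrt{i_a}$ for $i_a\le n/2$, and their mirror images for
the other indices. The standardized increment across gap $a$ is
$(1+o(1))z_a+o(1)z_{a-1}+o(1)$. The factor for the middle gap, divided
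by $\gamma_{n+1}(n)$, is bounded and tends to $1$ locally uniformly. So
the rescaled integrand tends to $\prod\varphi_1(z_a)$ locally uniformly,
and it is dominated by $C\prod e^{-c|z_a|}$. Reducing the constant in
$h_i$ once more, we get
\[
  \eta(\bi)=\prod_{i\in\bi}a_i+o(1)\prod_{i\in\bi}\tilde a_i .
\]
Sets that are not separated contribute $o(1)$ to
$\sum_\bi\prod a_i^2$. Hence $Z$ differs by $o(1)$ in $L^2$ from
$\sum_\bi\prod_{i\in\bi}a_i\xi_i$.

Next we find $\sigma^2=\frac13\lim\sum a_i^2$. An end pile that is not
heavy contributes $o(1)$, by the proof of Lemma~\ref{lem:steps}(ii).
Suppose $\theta_1=p$ and put $n'=np^{2j}$. The cells in $[0,n')$ are
those for the parameters $(n',k-2j)$. These parameters have the same
$\Lambda$, and $\frac12\log n'\equiv\frac12\log n$ modulo $\Delta$ in
the arithmetic case. Apply Lemma~\ref{lem:covariance} to
$f_0(s,y)=\one_{[p^3,p]}(s)\varphi_s(y)$. This is allowed by
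\eqref{e:domination} and by approximation from above and below, since
$\nu$ has no atoms. As $n'\to\infty$, the range $p^3n'<i\le pn'$
contributes $(3\langle f_0,f_0\rangle+o(1))\Lambda^b$ to $\sum a_i^2$.
There are $(1+o(1))\log n/(2\log(1/p))$ such ranges. Therefore
\begin{equation}\label{e:sigma}
  \sigma^2=\frac{\lambda^b}{24\log(1/p)}\sum_{\text{heavy ends}}\
  \int_{p^3}^p\int_\R\varphi_{2s}(z)\,\cK(dz)\,\nu(ds),
\end{equation}
where $\nu$ is reflected in the term for pile $d$.

Finally, split the indices into $M$ intervals, each with
$\sum a_i^2\le C/M$, and omit one index between consecutive intervals.
By Lemma~\ref{lem:moment}, the terms that use an omitted index, or two
indices from one interval, have squared norm $O(1/M)+o(1)$. The other
terms add up to $\prod_{e=1}^M(1+X_e)$, where $X_e$ is the sum of
$a_i\xi_i$ over interval $e$. The $X_e$ are independent. We have
$a_i\le\Lambda$ and $|a_{i+1}-a_i|\le Ci^{-1/2}\tilde a_i$ in the left
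half, and likewise in the right half, so \eqref{e:clt} applies along
subsequences. The limiting variances are $O(1/M)$ and add up to
$\sigma^2$. As $M\to\infty$ the product tends in law to
$\exp(\sigma N-\sigma^2/2)$. This completes the proof of
Theorem~\ref{thm:profile}. \qed

\subsection*{The lower bound for $\kappa\ge0$}

Put $\lambda=\Lambda/\Lambda_n$. We let $n\to\infty$ first and then
$\lambda\to\infty$. In case (C), Lemma~\ref{lem:renewal} and
\eqref{e:sigma} give $\sigma^2\ge c\lambda^b$ along every convergent
subsequence. So the distance tends to $1$ by Theorem~\ref{thm:profile}.

In the other cases with $\kappa\ge0$ we have
$\Lambda^bn^\kappa=\lambda^b$, and we use a weighted form of Lalley's
test. Let $\mathcal Y$ be the set of $\sqrt n$-nodes $y$ with
$\lambda_y\le1$. If $\kappa>0$, these are all the $\sqrt n$-nodes. If
$\kappa=0$, then $\Lambda$ is bounded, while a node chosen with
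probability $\nu_y$ has a number of non-heavy letters that tends to
infinity in probability. In both cases
$\sum_{\mathcal Y}\nu_y\to1$. By \eqref{e:mass},
$\sum_{\mathcal Y}M_y^2\asymp\lambda^b\sqrt n$, with constants that do
not depend on $\lambda$. Let $s_y$ be the left endpoint of $J_y$ and put
\[
  a_i=n^{-1/2}\sum_{y\in\mathcal Y}M_ye^{-|i-s_y|/\sqrt n},\qquad
  X=\sum_ia_i\xi_i .
\]
Then $\sum a_i^2\le C\lambda^b$. For independent $V_i$, the statistic
$X$ has mean $0$ and variance at most $C\lambda^b$.

Now sort $V$ along $G$ and condition on $G$. For $i\in G$ we have
$\xi_i=1$. The remaining signs form a $1$-dependent sequence, so the
variance is still at most $C\lambda^b$. If $i\notin G$ separates groups
of $v$ and $v'$ points, then $\xi_i$ has mean
\[
  2\binom{v+v'}{v}^{-1}-1\ \ge\ -\frac{(v-1)+(v'-1)}3 .
\]
With probability $1-o(1)$ all blocks have at most $\log n$ vertices, and
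then $a_i$ changes by a factor $1+o(1)$ along each block and its
neighbors. On this event
$\E(X\mid G)\ge(\frac13-o(1))\sum_{i\in G}a_i$.

Let $N_y$ count the cells of $J_y$ that contain at least two points.
Then $\E N_y\asymp M_y$ for $y\in\mathcal Y$. The indicators for
different cells are negatively correlated, so $\sum M_yN_y$ has variance
at most $C\sum M_y^3\le C(\sum M_y^2)^{3/2}$. Thus
$\sum M_yN_y\ge c\lambda^b\sqrt n$ with probability $1-o(1)$. On the
event $\max|T_i-i|\le M\sqrt n$ it follows that
\[
  \E(X\mid G)\ge ce^{-M}n^{-1/2}\sum M_yN_y\ge ce^{-M}\lambda^b .
\]
The probability of that event tends to $1$ as $M\to\infty$, uniformly in
$n$. Apply Chebyshev's inequality under both laws, and let
$\lambda\to\infty$ and then $M\to\infty$. The distance tends to $1$.

\subsection*{The lower bound for $\kappa<0$}

Here the test looks for increasing runs at positions that have a short
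description.

\begin{lemma}\label{lem:runs}
  Suppose that there are $m\ge1$ cells of length at least $\alpha\ge2$,
  with left endpoints $t_1<\dots<t_m$. Put $t_0=0$ and suppose that
  $\sum_a\log(2+t_a-t_{a-1})\le Bm$. With $v=\lfloor\alpha/2\rfloor$,
  \[
    \|P^{*k}-U\|_{TV}\ge1-\frac{B+8}{\alpha}-\Big(\frac{2e^{2\alpha}}{\sqrt{v!}}\Big)^m .
  \]
\end{lemma}

\begin{proof}
  Consider the event that there are integers $0=i_0\le i_1\le\dots\le i_m$
  with $\sum\log(2+i_a-i_{a-1})\le\alpha m$, such that the sequence
  increases on at least $m/2$ disjoint intervals of the form
  $(i_a,i_a+v]$. The number of choices of the $i_a$ is at most
  $e^{2\alpha m}(\sum_{j\ge2}j^{-2})^m\le e^{2\alpha m}$. So for
  independent $V_i$ the event has probability at most
  $e^{2\alpha m}2^m(v!)^{-m/2}$.

  For the sorted sequence, let $i_a$ be the number of points to the left
  of $t_a$. By Jensen's and Markov's inequalities, the logarithmic
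  condition fails with probability at most $B/\alpha$. Each chosen cell
  has fewer than $v$ points with probability at most $4/\alpha$. So more
  than half of them do with probability at most $8/\alpha$.
\end{proof}

It remains to find such cells with $\alpha\ge c\lambda$ and
$B\le\log(2+\alpha)+C$. If an end pile is heavy, reflect so that it is
pile $1$, and take the first cell with $m=1$.

If there are two heavy letters, take the $2^k$ cells spelled with them,
so that $\alpha=\Lambda=\lambda$. Among consecutive pairs of these
cells, $2^{k-h}$ first differ at the $h$th letter from the end. Such a
pair lies in a node of length $\alpha p^{-h}$. Since $t_1\le n$, this
gives $B\le\log(2+\alpha)+C$.

In case (I), let $R=\lfloor\log_2\log_2k\rfloor$ and
$x=k^{2^{-R}}\in[2,4)$. For $1\le j\le R$ put
\[
  H_j=\lceil2x^{2^{j-1}}\rceil,\qquad D_j=H_1+\dots+H_j,\qquad
  m_j=H_1\cdots H_j,\qquad m_0=1 .
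\]
Then $D_j\le Cx^{2^{j-1}}$ and $m_j\ge2^{j-2}x^{2^j}$. In particular
$D_R\le C\sqrt k\le k$ and $m_R\ge k/4$. Fix a letter of probability
$p'$. Take the $m_R$ cells ${*}\cdots{*}\,w_R\cdots w_1$, where $w_j$
has length $H_j$, contains this letter once, and is otherwise heavy.
Each has length $\alpha=\Lambda(p'/p)^R\asymp\lambda$. At most
$m_R/m_{j-1}$ consecutive pairs first differ inside $w_j$, and such a
pair lies in a node of length at most $\alpha C^{D_j}$. So we may take
\[
  B=\log(2+\alpha)+C\sum_{j=1}^R\frac{D_j}{m_{j-1}}+\frac{\log(2+n)}{m_R}
  \le\log(2+\alpha)+C .
\]
In each case the bound of Lemma~\ref{lem:runs} tends to $1$ as
$\lambda\to\infty$. This completes the proof of
Theorem~\ref{thm:window}. \qed

\begin{remark}\label{rem:two}
  For two piles put $z=(1-p)/p\in(0,1]$ and
  $\rho=\log(1+z^2)/\log(1+z)$, so that $b=4-2\rho$. The sign of
  $\kappa$ is that of $\sum\theta_i^{2b-3}-q^2$, which is the sign of
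  \[
    2z+z^3+(1+z^2)^2z^{4-4\rho}-1 .
  \]
  The ratio of the derivatives of $\log(1+z^2)$ and $\log(1+z)$ is
  $2z(1+z)/(1+z^2)$, which increases on $(0,1]$. So $\rho$ increases to
  $1$, and the displayed expression increases from $-1$ to $6$. Its only
  zero is $z\approx0.391$, which gives $\theta_*\approx0.719$. This is
  the transition near $0.72$ observed in \cite{Sel22}.
\end{remark}

\end{document}
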